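\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{natbib}
\newcommand{\Pb}{\bar\Phi}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Rej}{\mathcal{R}}
\newcommand{\J}{\mathcal{J}}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}

\title{Hochberg's procedure for arbitrarily correlated\\ two-sided Normal tests}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Hochberg's step-up procedure controls the familywise error rate of
two-sided Normal tests for every correlation matrix, every number of hypotheses, and
every level $\alpha\le 0.05$. Earlier proofs require two hypotheses or a positive
dependence condition. We regress the other statistics on one statistic at a time. In
this regression, positive dependence fails only through the tail whose sign disagrees
with the slope. We construct weights that cover the rejection region with a surplus, and
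we show that the surplus exceeds the contribution of this tail. The procedure is not
modified, and the correlation matrix need not be known.
\end{abstract}

\section{Introduction}
Confirmatory studies often test several hypotheses with correlated statistics. Let
$Z_1,\ldots,Z_m$ be test statistics, let $\Pb$ be the standard Normal survival function,
and let $p_i=2\Pb(|Z_i|)$ be the $i$th two-sided p-value $(i=1,\ldots,m)$. Suppose that
the first $n$ null hypotheses are the true ones and that
\begin{equation}\label{model}
(Z_1,\ldots,Z_n)'\sim N_n(0,R),
\end{equation}
where $R$ is an unknown correlation matrix. The familywise error rate is the probability
that at least one true null hypothesis is rejected.

Write $p_{(1)}\le\cdots\le p_{(m)}$ for the ordered p-values. The procedure of
\citet{hochberg} finds the largest $k$ with
\begin{equation}\label{stepup}
p_{(k)}\le \alpha/(m-k+1),
\end{equation}
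and rejects the hypotheses with the $k$ smallest p-values. It rejects nothing if there is
no such $k$. It makes every rejection made by the procedure of \citet{holm}.

Holm's procedure is valid under any dependence, but Hochberg's is not. Its usual
justification is the inequality of \citet{simes}, which has been proved for two-sided
Normal tests when $n=2$ and when $R$ has special structure. Whether Hochberg's procedure
is valid under \eqref{model} for general $R$ has, to our knowledge, been open since the
bivariate case was settled by \citet{hochbergrom} and \citet{samuelcahn}. We answer
this question at the level $0.05$ and at every smaller level.

\section{Error control under arbitrary correlation}
\subsection{Main result}
\begin{prop}\label{main}
Suppose that \eqref{model} holds and $0<\alpha\le0.05$. Then the familywise error rate of
Hochberg's procedure is at most $\alpha$, for every $m$, $n$, and $R$, and for any joint
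behavior of the statistics of the false null hypotheses.
\end{prop}
We prove Proposition \ref{main} in Appendix \ref{proofs}. The restriction on $\alpha$
enters through explicit constants. We make no claim for larger levels, or for the Simes
test itself.

The problem reduces to one about the true null hypotheses. Define
$$
N_j=\#\{i\le n: p_i\le\alpha/j\},\qquad
\Rej=\bigcup_{j=1}^n\{N_j\ge n-j+1\}.
$$
Suppose that a true null hypothesis is rejected, and set $j=m-k+1$ in \eqref{stepup}. At
most $j-1$ p-values exceed $\alpha/j$, and some true null p-value does not. If $j\le n$,
then $N_j\ge n-j+1$. If $j>n$, then $N_n\ge1$. So it suffices to show that
$P(\Rej)\le\alpha$. This probability is continuous in $R$, so we assume that $R$ is
positive definite.

\subsection{Related work}
\citet{sarkar} proved the Simes inequality under multivariate total positivity of order
two. The vector of absolute values in \eqref{model} has this property exactly when, after
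sign changes, the off-diagonal entries of $R^{-1}$ are nonpositive \citep{karlinrinott}.
\citet{by} weakened total positivity to positive regression dependence. Our Proposition
\ref{class} adds an error term to their summation argument, which we use in a form close
to that of \citet{blanchard}. \citet{gou} studied Hochberg's procedure under negative
dependence. For one-sided Normal tests it can exceed its level with only two hypotheses
\citep{hochbergrom}.

Recent work on arbitrary $R$ has concerned the Benjamini--Hochberg procedure.
\citet{dobriban} showed that it can fail to control the false discovery rate for
two-sided Normal tests, and \citet{lei} studied the size of the failure. \citet{ghosh}
and \citet{wei} gave upper bounds on its false discovery rate. Under the global null,
such bounds also bound $P(\Rej)$, but we know of none that gives $\alpha$ for every $R$.

\section{A class of weights}
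\subsection{Class definition}
Until the proof of Proposition \ref{main}, let $n\ge3$. Define $t_j$ by
$2\Pb(t_j)=\alpha/j$, and write $t=t_1$, $M=N_1$, and $N=N_n$. Let $\xi_j$ be a standard
Normal variable conditioned to exceed $t_j$.

For $l\ne i$, set $\rho_{il}=|R_{il}|$ and $Z_{il}={\rm sign}(R_{il}){\rm sign}(Z_i)Z_l$,
where ${\rm sign}(0)=1$. The regression of the other statistics on the $i$th shows that,
given $|Z_i|=z$,
\begin{equation}\label{reg}
Z_{il}=\rho_{il}z+(1-\rho_{il}^2)^{1/2}W_l,\qquad l\ne i,
\end{equation}
where $(W_l)$ is a centered Normal vector with unit variances whose distribution does not
depend on $z$. As $z$ increases, the event $p_l\le\alpha/k$ can cease to hold only when
$Z_{il}$ rises above $-t_k$. We measure this effect with
$$
m_{ilk}(z)=\Pb\left\{\frac{t_k+\rho_{il}z}{(1-\rho_{il}^2)^{1/2}}\right\},\qquad
d_{jk}=\frac1{n\alpha}\sum_{i\ne l}\{Em_{ilk}(\xi_j)-Em_{ilk}(\xi_n)\}.
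$$
Sums over $i\ne l$ are over ordered pairs. Define
$$
A_i=\one(p_l\le\alpha\text{ for all }l\ne i),\quad
A_i^+=\one(Z_{il}\ge t\text{ for all }l\ne i),\quad
B_i=\one(p_l\le\alpha/n\text{ for some }l\ne i).
$$

Our class consists of the sums $\Omega=\sum_{i=1}^n\omega_i$ of weights
\begin{equation}\label{weights}
\omega_i=\sum_{j=1}^n(G_{ij}-G_{i,j-1})\,\frac jn\,\one(p_i\le\alpha/j),
\qquad 0=G_{i0}\le G_{i1}\le\cdots\le G_{in}=1,
\end{equation}
where each $G_{ij}$ is a nondecreasing function of $A_i^+$ and the indicators
$I_{lk}=\one(p_l\le\alpha/k)$, for $l\ne i$ and $k=1,\ldots,n$.

\begin{prop}\label{class}
Suppose that changing one indicator $I_{lk}$ changes $G_{ij}$ by at most $\lambda_k$, and
does not change it when $j<j_k$. Then
$$E\Omega\le\alpha+\alpha^2\sum_{k=1}^n\lambda_kd_{j_k,k}.$$
\end{prop}
We prove Proposition \ref{class}, and the propositions that follow, in Appendix
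\ref{proofs}.

\subsection{Two members of the class}
Let $\J$ consist of $2$ and the integers $j$ with $2+(n-2)/40<j\le n-1$. For $n\le41$ this
is $\{2,\ldots,n-1\}$. Set $b_3=3$, and $b_j=2$ for $j\ne3$. For $j\in\J$, define
$$
g_{ij}=\min\left[1,\left\{1-b_j\left(1-\frac{\sum_{l\ne i}I_{lj}}{n-j}\right)\right\}_+\right],
\qquad \lambda_j=\min\left(1,\frac{b_j}{n-j}\right).
$$
Thus $g_{ij}$ rises to one as the other p-values come to fill the quota for a rejection at
the threshold $\alpha/j$. Let $H_{ij}=\max\{g_{ik}:k\in\J,\ k\le j\}$, with $H_{i1}=0$.

Set $\delta=(n-2)/n$, and define
$$
(a,\mu,\epsilon,\nu)=
\begin{cases}
(\delta,\ 1,\ 1,\ 2), & n=3,4,\\[2pt]
\left(\dfrac{3\delta}4,\ \dfrac43,\ \dfrac{4(n+1)}{7n-6},\ \dfrac43+2\epsilon\right), & n\ge5.
\end{cases}
$$
In both cases $\mu a=\delta$, $\epsilon\le1$, $\epsilon(1+a)\ge1+1/n$, and $\nu\le3$. Our two
members of the class are defined, for $1\le j\le n-1$, by
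$$
\Omega_1:\ G_{ij}=\max(A_i,H_{ij}),\qquad\qquad
\Omega_2:\ G_{ij}=\max(A_i,B_i,\epsilon H_{ij}^2).
$$

Their error terms are $e_H=\sum_{j\in\J}\lambda_jd_{jj}$, $e_B=d_{1n}$, and
$e_A=\min(d_{11},e_A')$, where
$$
e_A'=\frac1{n\alpha^2}\sum_{i=1}^nP(\alpha/n<p_i\le\alpha,\ A_i=1,\ A_i^+=0).
$$
To describe the surplus, let $(p,p')$ be the two-sided p-values of a standard bivariate
Normal pair with correlation $\rho\ge0$, and define
$$
\Gamma_j(\rho)=\frac{j}{\alpha^2}P(p\le\alpha/j,\ p'\le\alpha),\qquad
\bar\Gamma=\frac1{n(n-1)}\sum_{i\ne l}\Gamma_n(\rho_{il}),\qquad
w=\frac{P(M=n)}{\alpha^2}.
$$

\begin{prop}\label{criteria}
Let $K=(1+\mu)n/(n-1)$ and $F=(\nu e_H+e_B)n/(n-1)$. Then $P(\Rej)\le\alpha$ if either
\begin{equation}\label{C1}
\bar\Gamma-w\ge Ke_A+F
\end{equation}
or
\begin{equation}\label{C2}
\frac{a(n-1)}{(1+\alpha)n}\ge aw+e_A+e_H .
\end{equation}
\end{prop}
We use \eqref{C2} when $n\ge8$ and the correlations are weak overall. We use \eqref{C1} in
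all other cases.

\section{Finite sample analysis}
Our bounds depend on $R$ through
$$
\rho_0=\min_{i\ne l}\rho_{il},\qquad
\bar\rho^2=\frac1{n(n-1)}\sum_{i\ne l}\rho_{il}^2,\qquad
r=\frac{1+(n-1)\bar\rho}{n}.
$$
Note that $r=1/2$ exactly when $\bar\rho$ equals $\rho_*=(n-2)/\{2(n-1)\}$. Let $\phi$ be the
standard Normal density, $h=\phi/\Pb$, and $\eta_j=h(t_j)/t_j-1$. Define
$$
f_j=\frac{1+\eta_j}{2e}\log\{1+2\eta_j\log(n/j)\},\qquad
D(\rho)=(1-\rho^2)^{1/2}\exp\left(-\frac{t^2\rho^2}{1-\rho^2}\right),\qquad
T(\rho)=\frac{t^2}{1-\rho^2}.
$$
We first bound the error terms.

\begin{prop}\label{errors}
If $\alpha\le0.05$, then the following hold.
\begin{enumerate}
\item[(i)] For $j\le k$,
$$d_{jk}\le\frac{n-1}{2k}\min\left\{D(\rho_0)f_j,\
\Big(1-\frac jn\Big)\exp\Big(-\frac{t_j^2\rho_0}{1-\rho_0}\Big)\right\}.$$
\item[(ii)] $e_A\le w\le\min\{\alpha^{1/r-2},\Gamma_1(\rho_0)\}$.
\item[(iii)] With $T=T(\rho_0)$,
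$$Ke_A\le\frac7{3\alpha}\,\frac{\Pb\{(1+\rho_0)\sqrt T\}}{\Pb(\rho_0\sqrt T)}
\le\frac73e^{-3\rho_0}.$$
\end{enumerate}
\end{prop}
Parts (ii) and (iii) prevent $e_A$ from growing with $n$. The next proposition bounds the
surplus from below. It involves only the bivariate Normal distribution.

\begin{prop}\label{pairs}
The function $\Gamma_j(\rho)$ is nondecreasing in $j$ and $\rho$. With
$\theta=\min\{1,(n-1)/7\}$,
\begin{equation}\label{mix}
\Gamma_n\ge\theta\Gamma_8+(1-\theta)\Gamma_1.
\end{equation}
If $\alpha\le0.05$ and $0\le\rho'\le\rho<1$, then the following hold.
\begin{enumerate}
\item[(i)] $\Gamma_1(\rho)-\Gamma_1(\rho')\ge10.4(\rho^2-\rho'^2)$.
\item[(ii)] If $\rho\le1/2$, then $\Gamma_3(\rho)-\Gamma_1(\rho)\ge4.3\rho^2$ and
$\Gamma_8(\rho)-\Gamma_1(\rho)\ge8.2\rho^2$.
\item[(iii)] If $\rho'\le0.4$, then $\Gamma_8(\rho)-\Gamma_8(\rho')\ge18(\rho^2-\rho'^2)$.
\item[(iv)] If $\rho\ge1/2$ and $T=T(\rho)$, then
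$\alpha\{\Gamma_3(\rho)-\Gamma_1(\rho)\}\ge0.063\,T^{-1/2}e^{-T/8}$.
\end{enumerate}
\end{prop}

\section{Numerical constants}\label{constants}
We now evaluate the bounds in Proposition \ref{errors}(i). Each number below comes from a
displayed elementary formula and holds for all $\alpha\le0.05$. Appendix \ref{tails} gives
$\eta_1\le0.193$, $\eta_2\le0.155$, $\eta_3\le0.139$, and $\eta_4\le0.130$, and shows that
$\eta_j$ decreases in $j$. So
\begin{equation}\label{fbounds}
f_1\le0.22\log(1+0.386\log n),\quad
f_2\le0.213\log\{1+0.31\log(n/2)\},\quad
f_j\le c_J\log(n/j)
\end{equation}
for $j\ge J$, where $c_J=\eta_J(1+\eta_J)/e$. In particular, $c_3\le0.0583$ and
$c_4\le0.0541$.

For $n\le7$, we substitute \eqref{fbounds} into
\begin{equation}\label{direct}
e_A\le\frac{(n-1)f_1}2,\qquad
e_H\le\sum_{j\in\J}\frac{(n-1)\lambda_jf_j}{2j},\qquad
e_B\le\frac{(n-1)f_1}{2n}.
\end{equation}
Table \ref{small} reports the results. By Proposition \ref{errors}(i), its bounds on $e_A$,
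$e_H$, $F$, and $Ke_A+F$ remain valid after multiplication by $D(\rho_0)$. The table uses
$\beta=10.4+7.6\theta$.

\begin{table}[ht!]
\centering
\caption{\label{small} Constants for $n\le7$. The five middle columns are upper bounds and
the last two columns are lower bounds.}
\begin{tabular}{c|ccccc|cc}
\hline
$n$ & $e_A$ & $e_H$ & $K$ & $F$ & $Ke_A+F$ & $\beta\rho_*^2$ & $8.2\,\theta\min(\rho_*^2,0.16)$\\
\hline
3 & 0.078 & 0.013 & 3.00 & 0.078 & 0.32 & 0.78 & 0.14\\
4 & 0.142 & 0.040 & 2.67 & 0.16 & 0.54 & 1.51 & 0.39\\
5 & 0.213 & 0.062 & 2.92 & 0.29 & 0.92 & 2.07 & 0.65\\
6 & 0.290 & 0.093 & 2.80 & 0.39 & 1.21 & 2.53 & 0.93\\
7 & 0.370 & 0.112 & 2.73 & 0.44 & 1.46 & 2.93 & 1.12\\
\hline
\end{tabular}
\end{table}

For $n=8$ and $n=9$, the sum in \eqref{direct} is at most $0.129$ and $0.145$, respectively.
For $n\ge10$, let $J$ be the second smallest element of $\J$. Then $J=3$ for $n\le41$, while
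$J\ge4$ and $J-1>n/40$ for $n\ge42$. The function $\log(1/u)/\{u(1-u)\}$ decreases on $(0,1)$,
and its integral over $(u_0,1)$ is at most $\frac12\log^2u_0+\pi^2/6$. Therefore
\begin{equation}\label{eH}
e_H\le\min\left\{\frac{(n-1)f_2}{2(n-2)},\frac12\right\}
+\one(n\le41)\frac{(n-1)c_3\log(n/3)}{6(n-3)}
+c_J\left(\frac12\log^2\frac n{J-1}+\frac{\pi^2}6\right),
\end{equation}
where the middle term accounts for $b_3=3$. Also,
$F\le \nu e_Hn/(n-1)+\min(f_1,1)/2$.

Table \ref{large} evaluates each monotone factor in these bounds at the unfavorable end of
the stated range. For its last row we use $\eta_J\le t_J^{-2}$. If $10^5<n\le10^9$, then
$t_J>4.26$, and \eqref{eH} gives $e_H\le0.22+0.19$. If $n>10^9$, then $t_J>5.99$, and
\eqref{eH} gives $e_H\le0.50+0.10$. The last three columns are
$$
L_1=\frac{a(n-1)}{1.05\,n},\qquad
L_2=1+18\left(\frac{0.3n-1}{n-1}\right)^2-0.078(1+K),\qquad
L_3=18\rho_*^2.
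$$

\begin{table}[ht!]
\centering
\caption{\label{large} Constants for $n\ge8$. The three middle columns are upper bounds and
the last three columns are lower bounds.}
\begin{tabular}{c|ccc|ccc}
\hline
$n$ & $e_H$ & $K$ & $F$ & $L_1$ & $L_2$ & $L_3$\\
\hline
8 to 9 & 0.145 & 2.67 & 0.53 & 0.46 & 1.43 & 3.30\\
10 to 13 & 0.28 & 2.60 & 0.92 & 0.51 & 1.60 & 3.55\\
14 to 24 & 0.37 & 2.52 & 1.15 & 0.56 & 1.81 & 3.83\\
25 to 41 & 0.47 & 2.44 & 1.36 & 0.63 & 2.05 & 4.13\\
42 to $10^5$ & 0.62 & 2.40 & 1.80 & 0.66 & 2.17 & 4.28\\
above $10^5$ & 0.60 & 2.34 & 1.99 & 0.71 & 2.35 & 4.49\\
\hline
\end{tabular}
\end{table}

Table \ref{large} shows that, for all $n\ge8$,
\begin{equation}\label{checks}
L_1\ge e_H+0.033,\qquad L_2\ge F,\qquad L_3\ge K+F.
\end{equation}

We need one more bound for large $\rho_0$. The sum $\sum_{j\in\J}b_j/(2j)$ is at most $3.45$
for $n\le41$. For $n\ge42$ it is at most $1/2+\log40$, and then $\nu\le2.53$. So its product
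with $\nu$ is always less than $11$. The second bound in Proposition \ref{errors}(i) now gives,
for all $n\ge3$,
\begin{equation}\label{Fabs}
F\le11\exp\left(-\frac{t_2^2\rho_0}{1-\rho_0}\right)
+\frac12\exp\left(-\frac{t^2\rho_0}{1-\rho_0}\right).
\end{equation}

\appendix
\section{Appendix}
\subsection{Facts about the Normal distribution}\label{tails}
Our proofs use the following published results.
\begin{enumerate}
\item[(F1)] If $W$ is centered Normal and $C$ is convex and symmetric about the origin, then
$P(W+zv\in C)$ is nonincreasing in $z\ge0$ for each vector $v$ \citep{anderson}. As in
\citet{sidak}, it follows from \eqref{reg} that $P(p_l\le\alpha\mid|Z_i|=z)$ and
$E(B_i\mid|Z_i|=z)$ are nondecreasing in $z$.
\item[(F2)] If a Borel set has standard Normal measure $\Pb(d)$, then its open
$s$-neighborhood has measure at least $\Pb(d-s)$ \citep{sudakov,borell}.
\item[(F3)] If \eqref{model} holds, $\lambda I-R$ is positive semidefinite, and $u_i\ge0$, then
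$E\prod_iu_i(Z_i)\le\prod_i\{Eu_i(Z_i)^\lambda\}^{1/\lambda}$. This is a form of the
Brascamp--Lieb inequality \citep[Theorem 1]{chen}.
\item[(F4)] The derivative of a standard bivariate Normal upper orthant probability with
respect to the correlation is the density at the corner \citep{plackett}.
\item[(F5)] The function $h$ is increasing and convex \citep{sampford}. Also,
$h'(x)=h(x)\{h(x)-x\}$, and $x<h(x)<x+1/x$ for $x>0$.
\item[(F6)] For $x>0$, $x\coth x-1\ge x^2/\{1+(x^2+4)^{1/2}\}$. This is the lower bound of
\citet{amos} for the Bessel function ratio $I_{3/2}/I_{1/2}$.
\end{enumerate}

Let $X$ be standard Normal and $x>0$. Integration by parts gives
$h(x)/x-1=E(X^{-2}\mid X>x)$, which decreases in $x$. The function $x\{h(x)-x\}$ increases,
because it is the mean of the density on $(0,\infty)$ proportional to
$\exp\{-v-v^2/(2x^2)\}$.

Set $q(x)=xh(x)$. The derivatives of $x$, $\log x$, $x^2$, and $q(x)$ with respect to
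$\ell=-\log\Pb(x)$ are
\begin{equation}\label{ell}
\frac1{h(x)},\qquad \frac1{q(x)},\qquad \frac{2x}{h(x)},\qquad 1+x\{h(x)-x\}.
\end{equation}
The first two decrease in $x$, and the last two increase. Passing from $t$ to $t_j$ adds
$\log j$ to $\ell$. So as $\alpha$ decreases, the quantities $\eta_j$, $t_j-t$, and $t_j/t$
decrease, while $t_j^2-t^2$ and $q(t_j)-q(t)$ increase. At $\alpha=0.05$, the rounded values are
$$
\begin{array}{c|ccccc}
j&1&2&3&4&8\\ \hline
t_j&1.9600&2.2414&2.3940&2.4977&2.7344\\
h(t_j)&2.3378&2.5887&2.7264&2.8207&3.0374
\end{array}
$$
Hence, for $\alpha\le0.05$, the bounds on $\eta_j$ in Section \ref{constants} hold, and
\begin{equation}\label{nums}
\begin{gathered}
t^2\ge3.84,\qquad t_2^2-t^2\ge1.18,\qquad t_4\le1.275\,t,\qquad t_8\le1.4\,t,\qquad
\alpha\le0.342\,e^{-t^2/2},\\
q(t)\ge4.58,\qquad q(t_3)-q(t)\ge1.94,\qquad q(t_8)-q(t)\ge3.72,\qquad t\{h(t)-h(0)\}\ge3 .
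\end{gathered}
\end{equation}

\subsection{Proofs}\label{proofs}

\begin{proof}[Proof of Proposition \ref{class}]
Fix $i$ and let $\bar G_j(z)=E(G_{ij}\mid|Z_i|=z)$. Summation by parts in \eqref{weights} gives
$$
E\omega_i=\frac\alpha n\left[1+\sum_{j=1}^{n-1}\{E\bar G_j(\xi_j)-E\bar G_j(\xi_{j+1})\}\right].
$$
Take $z<z'$ and use the same $(W_l)$ for both values in \eqref{reg}. Then $A_i^+$ does not
decrease. The indicator $I_{lk}$ can decrease only if $Z_{il}$ passes from at most $-t_k$ to
above $-t_k$, an event of probability $m_{ilk}(z)-m_{ilk}(z')$. It follows that
$$
\bar G_j(z)-\sum_{k:\,j_k\le j}\lambda_k\sum_{l\ne i}m_{ilk}(z)
$$
is nondecreasing in $z$. Since $\xi_{j+1}$ is stochastically larger than $\xi_j$,
$$
E\bar G_j(\xi_j)-E\bar G_j(\xi_{j+1})\le
\sum_{k:\,j_k\le j}\lambda_k\sum_{l\ne i}\{Em_{ilk}(\xi_j)-Em_{ilk}(\xi_{j+1})\}.
$$
The sum over $j$ telescopes. Summing over $i$ gives the bound.
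\end{proof}

\begin{proof}[Proof of Proposition \ref{criteria}]
\emph{Expected values.} We first show that
\begin{equation}\label{means}
E\Omega_1\le\alpha+\alpha^2(e_A+e_H),\qquad
E\Omega_2\le\alpha+\alpha^2\{e_A+e_B+(\nu-\mu)e_H\}.
\end{equation}
For $k\in\J$, changing $I_{lk}$ changes $H_{ij}$ by at most $\lambda_k$, and only for $j\ge k$.
It changes $\epsilon H_{ij}^2$ by at most $2\epsilon\lambda_k$. When $n\le4$, every $g_{ij}$ is
zero or one, so $\epsilon H_{ij}^2=H_{ij}$. In both cases the change is at most
$(\nu-\mu)\lambda_k$. The variables $A_i$ and $B_i$ depend only on the $I_{l1}$ and the $I_{ln}$,
respectively. So Proposition \ref{class} gives \eqref{means} with $d_{11}$ in place of $e_A$.

Now let $\omega_i^+$ be the weight obtained by replacing $A_i$ with $A_i^+$. It differs from
$\omega_i$ only if $A_i=1$ and $A_i^+=0$. In that case $\omega_i=\one(p_i\le\alpha)/n$, while
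$\omega_i^+\ge\one(p_i\le\alpha/n)/n$. Therefore $E\sum_i(\omega_i-\omega_i^+)\le\alpha^2e_A'$.
Proposition \ref{class} applies to the $\omega_i^+$ with $\lambda_1=0$. This gives \eqref{means}
with $e_A'$ in place of $e_A$, and hence \eqref{means}.

\emph{Lower bounds on the sums.} If $M=n$, then $\Omega_1=\Omega_2=1$. Suppose that $M<n$. Every
$i$ with $p_i\le\alpha$ has $A_i=0$. Let $g_j$ be the value of $g_{ij}$ when
$\sum_{l\ne i}I_{lj}$ is replaced by $N_j-1$, and define $H_j$ in the same way. If
$p_i\le\alpha/j$, then $H_{ik}=H_k$ for $k\le j$. Writing $H=H_{n-1}$ and $g=g_2$, we obtain
$$
\Omega_1=\sum_{j\in\J}(H_j-H_{j-1})\frac{jN_j}n+(1-H)N.
$$
If $g>0$, then $N_2-1\ge(1+g)(n-2)/2$, so $2N_2/n\ge1+\delta g$. If $g_3>0$, then $3N_3>2n-3$.
If $4\le j\le n-1$ and $g_j>0$, then $2N_j\ge n-j+3$, and $j(n-j+3)\ge4(n-1)$. So
$jN_j/n\ge2(n-1)/n=1+\delta$ whenever $j\ge3$ and $g_j>0$. Consequently,
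\begin{equation}\label{O1}
\Omega_1\ge H+\delta(H-g+g^2)+(1-H)N\ge H+aH^2+(1-H)N.
\end{equation}
The last step uses $H-g+g^2\ge H^2-Hg+g^2\ge3H^2/4$ for $n\ge5$, and $g\in\{0,1\}$ for $n\le4$.
When $N=0$, the same calculation gives
\begin{equation}\label{O2}
\Omega_2\ge\epsilon\{g^2(1+\delta g)+(H^2-g^2)(1+\delta)\}.
\end{equation}

Let $\mathcal M$ be the event that $M<n$ and $N_j\ge n-j+1$ for some $2\le j\le n-1$. It contains
$\{M<n,\ N\ge2\}$. We claim that
\begin{equation}\label{mid}
\Omega_1\ge1+a\ \text{ on }\mathcal M,\qquad
\Omega_2\ge\epsilon(1+a)\ \text{ on }\mathcal M\cap\{N=0\}.
\end{equation}
If the index $j$ lies in $\J$, then $H=1$, and the claim follows from \eqref{O1}, \eqref{O2}, and
$1-g^2+g^3\ge1-g+g^2$. Otherwise $n\ge42$ and $N_2\ge n-j+1$, so
$g\ge1-2(j-2)/(n-2)\ge0.95$ and $\delta\ge0.95$. Then $\Omega_1$, and $\Omega_2/\epsilon$ when
$N=0$, are at least $g^2(1+\delta g)\ge0.902+0.857\delta\ge1+3\delta/4$. This proves \eqref{mid}.

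\emph{Condition \eqref{C1}.} Let $c=(n-1)/n$. We claim that
\begin{equation}\label{cover}
\frac{N(n-M)}n+c\,\one(M=n)+\Omega_2+\mu\Omega_1\ge(c+1+\mu)\one_{\Rej}.
\end{equation}
The left side is nonnegative, and equality holds when $M=n$. Three cases remain, each with $M<n$.
\begin{itemize}
\item If $N\ge2$, then every $B_i=1$, so $\Omega_2=M/n$. By \eqref{mid}, the left side is at least
$(2n-M)/n+\mu+\delta\ge1+1/n+\mu+\delta=c+1+\mu$.
\item If $N=1$, the $M-1$ indices with $\alpha/n<p_i\le\alpha$ each contribute $1/n$ to $\Omega_2$.
The index with $p_i\le\alpha/n$ has $G_{i1}=0$ and $G_{i,n-1}=\epsilon H^2$, so it contributes at
least $1-\epsilon H^2+2\epsilon H^2/n=1-\delta\epsilon H^2$. By \eqref{O1}, the left side is at least
$c+1+\mu+\delta(1-\epsilon)H^2$.
\item If $N=0$ and $\Rej$ occurs, then $\mathcal M$ occurs. By \eqref{mid}, the left side is at least
$(\epsilon+\mu)(1+a)\ge1+1/n+\mu+\delta=c+1+\mu$.
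\end{itemize}
We have $EN=\alpha$ and $E\{N(M-1)\}=(n-1)\alpha^2\bar\Gamma$. Taking expectations in \eqref{cover}
and using \eqref{means},
$$
(c+1+\mu)\{P(\Rej)-\alpha\}\le c\,\alpha^2\{Ke_A+F-(\bar\Gamma-w)\}.
$$
So \eqref{C1} is sufficient.

\emph{Condition \eqref{C2}.} Let $U=E\{N\one(N\ge2)\}=\alpha-P(N=1)$. By (F1),
$$
U=\sum_iE\{B_i\one(p_i\le\alpha/n)\}\ge\frac\alpha n\sum_iEB_i
\ge\alpha c\,P(N=1)=\alpha c(\alpha-U),
$$
so $U\ge c\alpha^2/(1+\alpha)$. Since $\Rej\subset\{N=1\}\cup\{M=n\}\cup\mathcal M$,
$$
P(\Rej)\le\alpha-U+\alpha^2w+P(\mathcal M).
$$
From \eqref{O1} and \eqref{mid}, $\Omega_1\ge\one_{\Rej}+a\one_{\mathcal M}$. So
$$
P(\Rej)+aP(\mathcal M)\le\alpha+\alpha^2(e_A+e_H).
$$
Adding $a$ times the first of these two inequalities to the second shows that \eqref{C2} is
sufficient.
\end{proof}

\begin{proof}[Proof of Proposition \ref{errors}]
(i) Fix $i\ne l$. Write $\rho=\rho_{il}$, $s=(1-\rho^2)^{1/2}$, $m(z)=m_{ilk}(z)$, and
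$v=\rho t_kz/s$. Then
\begin{equation}\label{square}
\frac{(t_k+\rho z)^2}{s^2}=t_k^2+\frac{\rho^2(t_k^2+z^2)}{s^2}+\frac{2v}s .
\end{equation}
Since $ve^{-v/s}\le s/e$, we have for $z\ge t$ that
$$
-m'(z)=\frac{\phi(t_k)}{t_kz}\,ve^{-v/s}\exp\left\{-\frac{\rho^2(t_k^2+z^2)}{2s^2}\right\}
\le\frac{\alpha(1+\eta_j)}{2k}\,\frac{D(\rho_0)}{ez}.
$$
Here we used $\phi(t_k)/t_k=\alpha(1+\eta_k)/(2k)$ and the fact that $D$ decreases. Couple $\xi_j$
and $\xi_n$ by $\Pb(\xi_n)=(j/n)\Pb(\xi_j)$. By \eqref{ell},
$\xi_j^2\le\xi_n^2\le\xi_j^2+2\log(n/j)$. Jensen's inequality and $E\xi_j^{-2}=\eta_j$ give
$$E\log(\xi_n/\xi_j)\le\tfrac12\log\{1+2\eta_j\log(n/j)\}.$$
Integrating $-m'$ from $\xi_j$ to $\xi_n$ proves the first bound.

The distribution of $\xi_j$ is a mixture that gives weight $j/n$ to the distribution of $\xi_n$. So
$Em(\xi_j)-Em(\xi_n)\le(1-j/n)m(t_j)$. The function $\Pb(x)e^{x^2/2}$ decreases, so \eqref{square}
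gives $m(t_j)\le\Pb(t_k)\exp\{-t_j^2\rho/(1-\rho)\}$. This proves the second bound.

(ii) Each event in the definition of $e_A'$ implies $M=n$, so $e_A\le w$. The least correlated pair
gives $w\le\Gamma_1(\rho_0)$. The matrix $R-I$ has trace zero and squared Frobenius norm
$n(n-1)\bar\rho^2$. By the Cauchy--Schwarz inequality, its largest eigenvalue is at most
$(n-1)\bar\rho$. So (F3) applies with $\lambda=nr$, and $P(M=n)\le\alpha^{1/r}$.

(iii) Fix $i$ and $|Z_i|=z\ge t$. In \eqref{reg}, write $W_l=u_l'X$, where the $u_l$ are unit vectors
and $X$ is a standard Normal vector. For each sign vector $\sigma$ with at least one negative entry,
define two sets of values of $X$:
$$
C_\sigma=\{\sigma_lZ_{il}\ge t\text{ for all }l\ne i\},\qquad
O_\sigma=\{\sigma_lZ_{il}>0\text{ for all }l\ne i\}.
$$
The union of the $C_\sigma$ is $\{A_i=1,\ A_i^+=0\}$, and the $O_\sigma$ are disjoint. Write
$P(C_\sigma)=\Pb(d_\sigma)$. A negative entry of $\sigma$ shows that $d_\sigma\ge(1+\rho_0)\sqrt T$.

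Each $Z_{il}$ is a Lipschitz function of $X$ with constant at most $(1-\rho_0^2)^{1/2}$. So
$O_\sigma$ contains the open $\sqrt T$-neighborhood of $C_\sigma$, and
$P(O_\sigma)\ge\Pb(d_\sigma-\sqrt T)$ by (F2). The ratio $\Pb(x+y)/\Pb(x)$ decreases in both $x$ and
$y\ge0$. Since $\sum_\sigma P(O_\sigma)\le1$,
$$
\sum_\sigma P(C_\sigma)\le\frac{\Pb\{(1+\rho_0)\sqrt T\}}{\Pb(\rho_0\sqrt T)}
\le\frac{\Pb(t+\rho_0t)}{\Pb(\rho_0t)}
=\alpha\exp\left[-\int_0^{\rho_0t}\{h(t+x)-h(x)\}\,dx\right].
$$
By the convexity of $h$ and \eqref{nums}, the last expression is at most $\alpha e^{-3\rho_0}$. The
result follows because $P(\alpha/n<p_i\le\alpha)=\alpha(n-1)/n$ and $K(n-1)/n\le7/3$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pairs}]
By (F1), $P(p\le x,\ p'\le\alpha)$ is a concave function of $x$ that vanishes at zero. This gives
monotonicity in $j$. For $n\le8$, interpolating between $x=\alpha/8$ and $x=\alpha$ gives \eqref{mix}.

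Set $u=\rho^2/(1-\rho^2)$ and $y=\{u(1+u)\}^{1/2}=\rho/(1-\rho^2)$. Applying (F4) to the four corners,
\begin{equation}\label{deriv}
\frac{d\Gamma_j}{d(\rho^2)}=\frac{q(t_j)q(t)}2\,\zeta(t_j,u),\qquad
\zeta(\tau,u)=(1+u)^{3/2}e^{-u(\tau^2+t^2)/2}\,\frac{\sinh(\tau ty)}{\tau ty}.
\end{equation}
This is positive, which gives monotonicity in $\rho$. Also, $\Gamma_j(0)=1$ and $\Gamma_j(1)=1/\alpha$.

(i) Expanding the even function $\one(|x|\ge t)$ in Hermite polynomials shows that $\Gamma_1$ is a power
series in $\rho^2$ with nonnegative coefficients. So $\zeta(t,u)\ge\zeta(t,0)=1$, and the claim follows
from $q(t)^2/2\ge10.4$.

(ii) We show that
\begin{equation}\label{zeta}
\zeta(\tau,u)\ge\zeta(t,u)\ge1\qquad\text{for } t\le\tau\le1.4\,t\text{ and }\rho\le1/2.
\end{equation}
Let $T=T(\rho)$ and $x=\tau ty\le1.4\rho T$. Then
$\tau\,\partial_\tau\log\zeta=x\coth x-1-x^2/T$. By (F6), this is nonnegative if $(T-1)^2\ge x^2+4$. It
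suffices that
$$(1-1.96\rho^2)T^2-2T-3\ge0.$$
If $T\ge5.12$, the left side is at least $0.51T^2-2T-3>0$. If $3.84\le T\le5.12$, then
$\rho^2\le1-3.84/T$, and the left side is at least $-0.96T^2+5.52T-3$. This concave function is positive
at both endpoints. So \eqref{zeta} holds. By \eqref{deriv}, for $j=3$ and $j=8$,
$$\Gamma_j(\rho)-\Gamma_1(\rho)\ge\tfrac12q(t)\{q(t_j)-q(t)\}\rho^2,$$
and \eqref{nums} gives the stated constants.

(iii) For fixed $\rho$, the derivative in \eqref{deriv} with $j=8$ is proportional to
$$h(t_8)h(t)\cdot e^{-u(t_8-t)^2/2}\cdot e^{-ut_8t}\sinh(yt_8t).$$
Since $y>u$, each of the three factors increases as $\alpha$ decreases. So it suffices to consider
$\alpha=0.05$. Then $19\le q(t_8)q(t)/2\le19.04$, and $b=t_8t$ lies between $5.35$ and $5.36$.

By \eqref{zeta}, the derivative exceeds $18$ for $u\le1/3$. We claim that it is log-concave in $u$ for
$u\ge1/3$. Up to an affine function of $u$, its logarithm is
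$$\{\log(1+u)-\tfrac12\log u+by\}+\log(1-e^{-2by}).$$
The last term is concave because $y$ is concave. Set $v=u/(1+u)\ge1/4$. The second derivative of the
term in braces, multiplied by $u^2$, is
$$\tfrac12-v^2-\tfrac14b\,v^{1/2}(1-v)\le\tfrac12-v^2-0.66(1-v)<0.$$
This proves the claim. It follows that $\Psi(\rho)=\Gamma_8(\rho)-18\rho^2$ increases on $[0,1/2]$ and
changes direction at most once. So $\Psi(\rho)\ge\min\{\Psi(\rho'),\Psi(1)\}$, and $\Psi(1)=2$.

It remains to check that $\Psi(0.4)\le2$. From $\sinh x\le xe^{x^2/6}$, we get
$\zeta(t_8,u)\le\exp\{u(0.64+4.79u)\}$. This bound is convex in $\rho^2$, equals one at $\rho=0$, and is
at most $1.35$ at $\rho=0.4$. Hence
$$\Psi(0.4)\le1+0.16\,(19.04\times1.175-18)<2.$$

(iv) Let $s=(1-\rho^2)^{1/2}$, and let $\psi(z)$ be the probability that $|\rho z+sX|\ge t$ for standard
Normal $X$. Then
$$
\alpha\{\Gamma_3(\rho)-\Gamma_1(\rho)\}=\int_t^\infty\psi'(z)\{P(\xi_3>z)-P(\xi_1>z)\}\,dz,\qquad
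\psi'(z)=\frac\rho s\,\phi\Big(\frac{t-\rho z}s\Big)\big(1-e^{-2\rho tz/s^2}\big).
$$
The integrand is nonnegative. On $[t_2,t_4]$, the difference in braces is at least $1/2$ and
$|t-\rho z|\le t/2$. Since $T\ge5.12$, the last factor of $\psi'$ is at least $0.994$. By \eqref{ell} and
\eqref{nums},
$$t_4-t_2\ge\frac{\log2}{(1+\eta_4)t_4}\ge\frac{0.48}t .$$
Finally, $\rho/(st)=\rho/(s^2\sqrt T)\ge2/(3\sqrt T)$. Multiplying these bounds gives
$$\alpha\{\Gamma_3(\rho)-\Gamma_1(\rho)\}\ge0.159\,T^{-1/2}\phi(\sqrt T/2)
\ge0.063\,T^{-1/2}e^{-T/8}.$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
The result is immediate for $n\le1$. For $n=2$,
$P(\Rej)=\alpha-\alpha^2\{\Gamma_2(\rho_{12})-\Gamma_1(\rho_{12})\}\le\alpha$. For $n\ge3$, we verify
\eqref{C1} or \eqref{C2} in three cases that cover all $R$.

\emph{Case 1: $\rho_0\ge1/2$.} Let $T=T(\rho_0)\ge5.12$. By Propositions \ref{errors}(ii) and \ref{pairs},
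$$\alpha(\bar\Gamma-w)\ge\alpha\{\Gamma_3(\rho_0)-\Gamma_1(\rho_0)\}\ge0.063\,T^{-1/2}e^{-T/8}.$$
By Proposition \ref{errors}(iii) and (F5),
$$
\alpha Ke_A\le\frac73\,\frac{\Pb(3\sqrt T/2)}{\Pb(\sqrt T/2)}
=\frac73\,\frac{h(\sqrt T/2)}{h(3\sqrt T/2)}e^{-T}
\le\frac73\Big(\frac13+\frac4{3T}\Big)e^{-T}\le1.4\,e^{-T}.
$$
We have $t^2/2+t^2\rho_0/(1-\rho_0)=T(1+\rho_0)^2/2\ge9T/8$. So \eqref{Fabs} and \eqref{nums} give
$$\alpha F\le0.342\,(11e^{-1.18}+0.5)\,e^{-9T/8}\le0.8\,e^{-T}.$$
The function $0.063\,T^{-1/2}e^{7T/8}$ increases for $T\ge5.12$ and exceeds $2.4$ at $T=5.12$. So
\eqref{C1} holds.

\emph{Case 2: $r\le1/2$.} Proposition \ref{pairs}, with $\rho'=0$, and Proposition \ref{errors}(ii) give
\begin{equation}\label{weak}
\bar\Gamma\ge1+\beta\bar\rho^2,\qquad e_A\le w\le20^{-(1/r-2)}\le(2r)^5.
\end{equation}
The last step uses $1/r-2\ge-2\log(2r)$ and $2\log20>5$.

Suppose that $n\ge8$, so $\beta=18$. If $r\le0.3$, then $aw+e_A\le1.75\times20^{-4/3}<0.033$, and \eqref{C2}
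follows from \eqref{checks}. If $0.3\le r\le0.5$, then \eqref{C1} holds provided that
$$1+18\bar\rho^2-(1+K)(2r)^5\ge F.$$
The function $r^5$ is convex in $\bar\rho^2$ wherever $3(n-1)\bar\rho\ge1$, which includes this range. So
it suffices to check the two endpoints. The left side is at least $L_2$ at $r=0.3$ and equals $L_3-K$ at
$r=0.5$. Both are at least $F$, by \eqref{checks}.

Suppose that $n\le7$. Set $x=\bar\rho^2/\rho_*^2\in[0,1]$ and $\gamma=(2/n)^{5/2}$. Then
$2r=2/n+\delta\sqrt x$. Using convexity twice,
$$(2r)^5\le(2/n+\delta x)^{5/2}\le\gamma+(1-\gamma)x.$$
By \eqref{weak}, $\bar\Gamma-w$ is at least the affine function
$$S(x)=(1-\gamma)(1-x)+\beta\rho_*^2x.$$
For $n=3$ we have $S\ge0.63$, and for $n=4$ we have $S\ge0.82$. So \eqref{C1} follows from Table \ref{small}.

For $n=5,6,7$, let $\bar e$ be the bound on $e_A$ in Table \ref{small}. We need
$S(x)\ge F+K\min\{\gamma+(1-\gamma)x,\bar e\}$. The function $S$ increases, so it suffices to check $x=0$ and
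$x=(\bar e-\gamma)/(1-\gamma)$. At $x=0$, the left side exceeds $0.89$ and the right side is below $0.6$. At
the second point, the left side exceeds $1.04$, $1.31$, and $1.62$, respectively, and the right side is at
most $0.92$, $1.21$, and $1.46$.

\emph{Case 3: $r>1/2$ and $\rho_0<1/2$.} Now $\bar\rho>\rho_*$. Since $w\le\Gamma_1(\rho_0)$, Proposition
\ref{pairs} gives
\begin{equation}\label{strong}
\bar\Gamma-w\ge
\begin{cases}
\beta(\bar\rho^2-\rho_0^2)+8.2\,\theta\rho_0^2, & \rho_0\le0.4,\\
8.2\,\theta\rho_0^2, & \rho_0>0.4.
\end{cases}
\end{equation}

Suppose that $n\ge8$. The concave function $\frac73(1-e^{-3\rho})-9.8\rho^2$ is nonnegative at $0$ and at
$0.4$. So if $\rho_0\le0.4$, then \eqref{strong}, \eqref{checks}, and Proposition \ref{errors}(iii) give
$$
\bar\Gamma-w\ge L_3-9.8\rho_0^2\ge\tfrac73+F-9.8\rho_0^2\ge\tfrac73e^{-3\rho_0}+F\ge Ke_A+F.
$$
If $\rho_0>0.4$, then $\bar\Gamma-w\ge1.31$. In this range $Ke_A\le0.71$ by Proposition \ref{errors}(iii), and
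$F\le0.43$ by \eqref{Fabs}. So \eqref{C1} holds.

Suppose that $4\le n\le7$. If $\rho_0\le0.3$, then \eqref{strong} gives
$\bar\Gamma-w\ge\beta\rho_*^2-10.4\times0.09$, which exceeds the bound on $Ke_A+F$ in Table \ref{small}. If
$\rho_0>0.3$, then \eqref{strong} gives $\bar\Gamma-w\ge8.2\,\theta\min(\rho_*^2,0.16)$. This exceeds the
tabulated bound multiplied by $0.66$, and $D(\rho_0)\le0.66$. So \eqref{C1} holds.

Finally, suppose that $n=3$, so $\rho_*=1/4$. If $\rho_0\le0.21$, then
$$\bar\Gamma-w\ge0.78-10.4\times0.21^2>0.32\ge Ke_A+F.$$
If $\rho_0>0.21$, then $D(\rho_0)\le0.82$, so $Ke_A+F\le0.263$. It suffices to show that
$\bar\Gamma-w\ge4.3/16$. For $\rho_0\ge1/4$, this follows from Proposition \ref{pairs}(ii). For $\rho_0<1/4$,
every $\rho\ge\rho_0$ satisfies
$$\Gamma_3(\rho)-\Gamma_1(\rho_0)\ge4.3\rho^2.$$
This follows from Proposition \ref{pairs}(ii) when $\rho\le1/2$. When $\rho>1/2$, it follows from Proposition
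\ref{pairs}(i), because $10.4(\rho^2-1/16)\ge4.3\rho^2$. Averaging over pairs gives
$\bar\Gamma-w\ge4.3\bar\rho^2\ge4.3/16$, which completes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem[Amos(1974)]{amos} Amos, D. E. (1974). Computation of modified Bessel functions and their ratios.
\emph{Mathematics of Computation} 28, 239--251.
\bibitem[Anderson(1955)]{anderson} Anderson, T. W. (1955). The integral of a symmetric unimodal function over a
symmetric convex set and some probability inequalities. \emph{Proceedings of the American Mathematical Society}
6, 170--176.
\bibitem[Benjamini and Yekutieli(2001)]{by} Benjamini, Y. and Yekutieli, D. (2001). The control of the false
discovery rate in multiple testing under dependency. \emph{Annals of Statistics} 29, 1165--1188.
\bibitem[Blanchard and Roquain(2008)]{blanchard} Blanchard, G. and Roquain, E. (2008). Two simple sufficient
conditions for FDR control. \emph{Electronic Journal of Statistics} 2, 963--992.
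\bibitem[Borell(1975)]{borell} Borell, C. (1975). The Brunn--Minkowski inequality in Gauss space.
\emph{Inventiones Mathematicae} 30, 207--216.
\bibitem[Chen et al.(2015)]{chen} Chen, W.-K., Dafnis, N., and Paouris, G. (2015). Improved H\"older and reverse
H\"older inequalities for Gaussian random vectors. \emph{Advances in Mathematics} 280, 643--689.
\bibitem[Dobriban(2026)]{dobriban} Dobriban, E. (2026). The Benjamini--Hochberg procedure can fail to control the
FDR for correlated two-sided Gaussian tests. arXiv:2607.12208.
\bibitem[Ghosh and Sarkar(2026)]{ghosh} Ghosh, D. and Sarkar, S. K. (2026). Further results on controlling the
false discovery rate in two-sided Gaussian mean testing. arXiv:2608.21267.
\bibitem[Gou and Tamhane(2018)]{gou} Gou, J. and Tamhane, A. C. (2018). Hochberg procedure under negative
dependence. \emph{Statistica Sinica} 28, 339--362.
\bibitem[Hochberg(1988)]{hochberg} Hochberg, Y. (1988). A sharper Bonferroni procedure for multiple tests of
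significance. \emph{Biometrika} 75, 800--802.
\bibitem[Hochberg and Rom(1995)]{hochbergrom} Hochberg, Y. and Rom, D. (1995). Extensions of multiple testing
procedures based on Simes' test. \emph{Journal of Statistical Planning and Inference} 48, 141--152.
\bibitem[Holm(1979)]{holm} Holm, S. (1979). A simple sequentially rejective multiple test procedure.
\emph{Scandinavian Journal of Statistics} 6, 65--70.
\bibitem[Karlin and Rinott(1981)]{karlinrinott} Karlin, S. and Rinott, Y. (1981). Total positivity properties of
absolute value multinormal variables with applications to confidence interval estimates and related
probabilistic inequalities. \emph{Annals of Statistics} 9, 1035--1049.
\bibitem[Lei(2026)]{lei} Lei, L. (2026). How much can Gaussian dependence inflate the Benjamini--Hochberg
procedure's FDR? arXiv:2607.14812.
\bibitem[Plackett(1954)]{plackett} Plackett, R. L. (1954). A reduction formula for normal multivariate integrals.
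\emph{Biometrika} 41, 351--360.
\bibitem[Sampford(1953)]{sampford} Sampford, M. R. (1953). Some inequalities on Mill's ratio and related
functions. \emph{Annals of Mathematical Statistics} 24, 130--132.
\bibitem[Samuel-Cahn(1996)]{samuelcahn} Samuel-Cahn, E. (1996). Is the Simes improved Bonferroni procedure
conservative? \emph{Biometrika} 83, 928--933.
\bibitem[Sarkar(1998)]{sarkar} Sarkar, S. K. (1998). Some probability inequalities for ordered MTP$_2$ random
variables: a proof of the Simes conjecture. \emph{Annals of Statistics} 26, 494--504.
\bibitem[\v{S}id\'ak(1967)]{sidak} \v{S}id\'ak, Z. (1967). Rectangular confidence regions for the means of
multivariate normal distributions. \emph{Journal of the American Statistical Association} 62, 626--633.
\bibitem[Simes(1986)]{simes} Simes, R. J. (1986). An improved Bonferroni procedure for multiple tests of
significance. \emph{Biometrika} 73, 751--754.
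\bibitem[Sudakov and Tsirelson(1974)]{sudakov} Sudakov, V. N. and Tsirelson, B. S. (1974). Extremal properties of
half-spaces for spherically invariant measures. \emph{Zapiski Nauchnykh Seminarov LOMI} 41, 14--24.
\bibitem[Wei(2026)]{wei} Wei, Z. (2026). Uniform FDR consistency of the Benjamini--Hochberg procedure under
Gaussian dependence. arXiv:2611.40273.
\end{thebibliography}

\end{document}
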